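\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fsl}{\mathfrak{sl}}
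\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dd}{{\tt d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title{The structure of infinite dimensional symmetries\\ with finite partition function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a locally convex Lie group with a smooth projective unitary representation. Suppose that some one-parameter subgroup has a Hamiltonian $H$ which is bounded below, with compact resolvent and smooth eigenvectors. We prove a dichotomy. Either the number of states grows at least exponentially with the energy, or the represented Lie algebra is, up to weak closure, built from Heisenberg algebras, finite dimensional simple Lie algebras, the three classical algebras of infinite rank, twisted loop algebras and the Witt algebra. The second alternative holds whenever $\tr e^{-\beta H}$ is finite for all $\beta>0$. Nothing is assumed about the structure of $G$.
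\end{abstract}

\tableofcontents

\section*{Introduction}

Symmetries of a quantum system act by projective unitary representations. For a Lie group $G$ modelled on a locally convex space, Janssens and Neeb \cite{JN15} showed that a smooth projective representation lifts to a central Lie group extension $G^\sharp$, so that it can be studied through the Lie algebra of $G^\sharp$. They illustrate this with three families: Heisenberg groups, the Virasoro group and twisted loop groups. Together with the finite dimensional groups and the classical groups of infinite rank, these families have dominated the theory of positive energy representations since \cite{PS86}. This paper asks whether there are any others.

Positivity and discreteness of the energy do not single out these families, because Kac--Moody algebras of indefinite type also have unitary highest weight modules. In those modules, however, the number $N(E)$ of states of energy at most $E$ grows exponentially. The partition function $\tr e^{-\beta H}$ then diverges above a finite temperature, the Hagedorn temperature. We show that this is the only way to leave the familiar families. In the absence of exponential growth, the simple constituents are the following complex Lie algebras, which we call \emph{standard}:
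\begin{enumerate}
\item[(S1)] the finite dimensional simple Lie algebras;
\item[(S2)] their direct limits $\fsl_\infty$, $\mathfrak{so}_\infty$ and $\mathfrak{sp}_\infty$;
\item[(S3)] the twisted and untwisted polynomial loop algebras of the algebras (S1);
\item[(S4)] the Witt algebra $\Der\C[t,t^{-1}]$.
\end{enumerate}

Our main results are as follows.
\begin{itemize}
\item Suppose that a smooth projective unitary representation of $G$ has discrete positive energy (Definition~\ref{def:dpe}). Then either $N(E)\geq e^{\kappa E}$ for some $\kappa>0$ and all large $E$, or the represented complexified Lie algebra of $G^\sharp$ has the same weak closure as a Lie algebra $\fg$ with
\[ \fs\subseteq\fg/\fr\subseteq\Der(\fs). \]
Here $\fs$ is a direct sum of standard Lie algebras, and $\fr$ is a locally solvable ideal spanned by diagonal operators and by bosonic creation and annihilation operators (Theorem~\ref{thm:main}).
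\item The same structure theorem holds, without any closure, for every $*$-Lie algebra of operators which has a root decomposition and contains such a Hamiltonian in its Cartan subalgebra (Theorem~\ref{thm:structure}).
\item If the time evolution is periodic, and $\Lie(G)$ is complete with only finitely many independent conserved charges, then $\fg$ can be taken to come from a dense subalgebra of $\Lie(G^\sharp)_\C$ itself. In this case $\fr$ is solvable and $\fs$ is a finite sum of algebras of types (S1), (S3) and (S4) (Corollary~\ref{cor:periodic}).
\end{itemize}
In general some closure operation is needed, since one may restrict a representation to any weakly dense subalgebra. For instance, the quasifinite modules of $W_{1+\infty}$ are obtained by restriction from algebras of infinite matrices \cite{KR93}. We do not classify the dense subalgebras, nor the extensions by $\fr$.

Earlier classifications of positive energy representations start from a given class of groups or algebras, such as gauge groups \cite{JN21}, the Virasoro group \cite{NS14} or locally affine Lie algebras \cite{Ne09}. The finite dimensional Lie algebras with a faithful unitary highest weight module are described in \cite{Ne00}. On the algebraic side, the closest result is Mathieu's classification \cite{Ma92}, conjectured by Kac \cite{Ka68}, of the simple $\Z$-graded Lie algebras with finite dimensional components and polynomial growth. Our algebras need not be simple or $\Z$-graded, their components may be infinite dimensional, and their growth need not be polynomial. Unitarity takes the place of these hypotheses, and we do not use Mathieu's theorem. In contrast with Borcherds' characterisation of generalised Kac--Moody algebras \cite{Bo88}, we assume no invariant bilinear form.

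The paper is organised as follows. In Section~\ref{sec:dyn}, we pass from a group representation to a Lie algebra with a root decomposition. In Section~\ref{sec:roots}, we divide the root vectors into three types, as in \cite{Ne00}, and derive the constraints imposed by positivity and growth. The idea of extracting growth from contragredient subalgebras of rank two goes back to \cite{Ka68}. The next three sections treat the three types for algebras of finite rank. The Witt algebra appears in Section~\ref{sec:witt}, the loop algebras in Section~\ref{sec:loop}, and the radical in Section~\ref{sec:rad}. In Section~\ref{sec:main}, we remove the restriction on the rank and prove the main theorem. Section~\ref{sec:appl} contains applications, and examples which show that the theorem is sharp.

\subsection*{Notation and terminology}

Scalar products are linear in the second argument, and $\N$ contains $0$. For locally convex Lie groups and smooth representations we use the definitions of \cite{JN15}; in particular, $\cH^\infty$ is the space of smooth vectors. Apart from the Lie algebras $\Lie(G)$ of Lie groups, all Lie algebras are complex. The centre of $\fk$ is $\fz(\fk)$. A Lie algebra is \emph{locally solvable} if its finitely generated subalgebras are solvable.

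\section{Dynamical Lie algebras}\label{sec:dyn}

In this section, we introduce the Lie algebras of operators with which we work, and attach one to every representation of discrete positive energy.

\subsection{Hamiltonians and split algebras}

\begin{Definition}(Hamiltonians)
A \emph{Hamiltonian} on a pre-Hilbert space $V\neq\{0\}$ is a symmetric operator $H$ such that $V$ is the algebraic direct sum of its eigenspaces $V_E$, and $V_{\leq E}:=\bigoplus_{E'\leq E}V_{E'}$ has finite dimension $N(E)$ for every $E\in\R$. It is \emph{subexponential} if
\[ \liminf_{E\to\infty}E^{-1}\log N(E)=0. \]
\end{Definition}

Since $N(E)\leq e^{\beta E}\tr e^{-\beta H}$, a Hamiltonian whose partition function is finite for all $\beta>0$ is subexponential.

Let $\cA_\varepsilon:=\prod_E\Hom(V_E,V_{E+\varepsilon})$. Then $\cA:=\bigoplus_{\varepsilon\in\R}\cA_\varepsilon$ is a $*$-algebra of operators on $V$. We regard it as a subspace of the space of all sesquilinear forms on $V$, and call the topology of pointwise convergence of forms the \emph{weak topology}. The products $\cA_\varepsilon\times\cA_\eta\to\cA_{\varepsilon+\eta}$ are weakly continuous.

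\begin{Definition}(Dynamical algebras)
A \emph{dynamical algebra} is a Lie subalgebra $\fg=\fg^*$ of $\cA$ containing $H$. It is \emph{split} if it comes with an abelian subalgebra $\fh=\fh^*$ containing $H$, and a root decomposition
\[ \fg=\fh\oplus\bigoplus_{\alpha\in\Delta}\fg_\alpha,\qquad
\fg_\alpha=\{x\in\fg: [h,x]=\alpha(h)x\text{ for all }h\in\fh\}, \]
with $0\notin\Delta$. It has \emph{finite rank} if moreover $\dim\fh<\infty$.
\end{Definition}

For a split algebra, $V$ is the orthogonal sum of its finite dimensional $\fh$-weight spaces $V^\mu$. Weights and roots are real on the space $\fh_\R$ of hermitian elements of $\fh$, and spans of roots are taken over $\R$. We call $\alpha(H)$ the \emph{energy} of $\alpha$. Root vectors are understood to be nonzero. Every ideal of $\fg$ is the sum of its weight spaces.

\subsection{From groups to split algebras}

Let $(\overline\rho,\cH)$ be a smooth projective unitary representation of a locally convex Lie group $G$. By \cite[Thm.~4.3, Cor.~4.5]{JN15}, it is induced by a smooth unitary representation $\rho$ of a central Lie group extension $G^\sharp$ of $G$ by $\T$. Let $t\mapsto g_t$ be a smooth one-parameter group in $G^\sharp$, and write $\rho(g_t)=e^{itH}$. Covariant representations are included by taking $G\rtimes\R$ in place of $G$.

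\begin{Definition}(Discrete positive energy)\label{def:dpe}
The representation has \emph{discrete positive energy} if $H$ is bounded below, has compact resolvent, and all its eigenvectors are smooth. We then write $V\subseteq\cH^\infty$ for the span of the eigenvectors, and $P_E$ for the orthogonal projection onto $V_E$.
\end{Definition}

\begin{Lemma}{\rm (Smoothness of eigenvectors)}\label{lem:torus}
Suppose that $H$ has compact resolvent and that $t\mapsto g_t$ factors through a smooth homomorphism $T\to G^\sharp$ from a torus. Then the eigenvectors of $H$ are smooth. This applies if the image of $g_t$ in $G$ is periodic.
\end{Lemma}

\begin{proof}
The space $V_E$ is a finite sum of weight spaces of $T$, and the projections $\psi\mapsto\int_T\overline{\chi(k)}\rho(k)\psi\,dk$ onto these preserve $\cH^\infty$. So $P_E\cH^\infty\subseteq\cH^\infty$ is a dense subspace of the finite dimensional space $V_E$, and hence equals it. In the periodic case, take for $T$ the pullback of $G^\sharp$ to the circle.
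\end{proof}

\begin{Proposition}{\rm (Split models)}\label{prop:split}
Let $\fm$ be either a dynamical algebra, or the algebra $\dd\rho(\Lie(G^\sharp)_\C)$ of a representation of discrete positive energy. Then there is a split dynamical algebra with the same weak closure as $\fm$.
\end{Proposition}

\begin{proof}
Let $\cF$ be the weak closure of $\fm$. For $X\in\fm$, define $X_\varepsilon\in\cA_\varepsilon$ by $X_\varepsilon v:=P_{E+\varepsilon}Xv$ for $v\in V_E$. We claim that $X_\varepsilon$ and $[X_\varepsilon,Y_\eta]$ lie in $\cF$ for $X,Y\in\fm$. For a dynamical algebra, they even lie in $\fm$. In the group case, $\fm$ is invariant under conjugation by $e^{itH}$, and for $v\in V$ we have
\[ \frac1R\int_0^R e^{-i\varepsilon t}e^{itH}Xe^{-itH}v\,dt\longrightarrow X_\varepsilon v\qquad(R\to\infty) \]
in norm. The same holds for the formal adjoints. Riemann sums therefore give $X^{(n)}\in\fm$ with $X^{(n)}v\to X_\varepsilon v$ and $X^{(n)*}v\to X_\varepsilon^*v$ for all $v\in V$. The claim now follows from
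\[ \la v,[X^{(n)},Y^{(n)}]w\ra=\la X^{(n)*}v,Y^{(n)}w\ra-\la Y^{(n)*}v,X^{(n)}w\ra. \]
Taking the component of degree $\varepsilon$ is weakly continuous, so $\cF_\varepsilon:=\cF\cap\cA_\varepsilon$ is the closure of $\{X_\varepsilon: X\in\fm\}$. Hence $\fd:=\bigoplus_\varepsilon\cF_\varepsilon$ is a dynamical algebra. It is dense in $\cF$, as every form is the weak sum of its components.

Let $\fh$ be the span of a maximal commuting set of hermitian elements of $\cF_0$. It contains $H$ and is its own centraliser in $\fd$. For $x\in\cF_\varepsilon$, let $x_\alpha$ be the component of $x$ which maps each $V^\mu$ to $V^{\mu+\alpha}$. On $V_{\leq E}$ only finitely many of these are nonzero, so $x_\alpha$ agrees there with $p(\ad h)x$ for some $h\in\fh$ and some polynomial $p$. Since $\cF_\varepsilon$ is closed, it contains $x_\alpha$. As $x=\sum_\alpha x_\alpha$ weakly, the split algebra $\fh\oplus\bigoplus_{\alpha\neq0}\fd_\alpha$ is dense in $\cF$.
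\end{proof}

\section{Root vectors}\label{sec:roots}

Let $\fg$ be a split dynamical algebra. In this section, we determine how its root vectors can interact.

\subsection{The three types}

For $x\in\fg_\alpha$ we have $x^*\in\fg_{-\alpha}$, and we put $h_x:=[x^*,x]\in\fh_\R$.

\begin{Definition}(Types of root vectors)
A root vector $x\in\fg_\alpha$ is \emph{compact}, \emph{Heisenberg} or \emph{noncompact} if $\alpha(h_x)$ is negative, zero or positive, respectively. A root is \emph{compact} (\emph{noncompact}) if it has a compact (noncompact) root vector; it may be neither. We write $\Delta_c$ for the set of compact roots, and $\Sigma$ for the set of roots of positive energy outside $\Delta_c$.
\end{Definition}

The vectors $x$ and $x^*$ have the same type. A compact vector $e\in\fg_\gamma$ is always normalised by $\gamma(h_e)=-2$. Then $e$, $f:=e^*$ and $\gamma^\vee:=-h_e$ form an $\fsl_2$-triple, and we write $s_\gamma\mu:=\mu-\mu(\gamma^\vee)\gamma$.

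\begin{Lemma}{\rm (Positivity)}\label{lem:pos}
\begin{itemize}
\item[\rm(i)] Every root vector $x$ satisfies $h_x\neq0$.
\item[\rm(ii)] For $\gamma\in\Delta_c$, all root vectors in $\fg_\gamma$ are compact, and $s_\gamma$ permutes the weights of $V$. We have $\Delta=\Delta_c\sqcup\Sigma\sqcup-\Sigma$.
\item[\rm(iii)] A root $\beta$ lies in $\Sigma$ if and only if some ray $\mu+\N\beta$ consists of weights.
\item[\rm(iv)] If $\alpha,\beta\in\Sigma$ and $x\in\fg_\alpha$, then $h_x\geq0$ on $V$ and $\beta(h_x)\geq0$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $x\in\fg_\alpha$ with $\alpha(H)\geq0$, and put $q:=\alpha(h_x)$. We have $V^\mu=(V^\mu\cap\ker x^*)\oplus xV^{\mu-\alpha}$, and $V^{\mu-k\alpha}=\{0\}$ for large $k$. So $V$ is spanned by the vectors $x^kv$ with $v\in V^\mu\cap\ker x^*$. These satisfy
\[ \|x^kv\|^2=\|v\|^2\prod_{j=1}^k j\big(\mu(h_x)+\tfrac12(j-1)q\big). \]
Thus $\mu(h_x)\geq0$ whenever $v\neq0$, and since $x\neq0$, the inequality is strict for some $v$. This proves (i). If $q\geq0$, then $h_x\geq0$ and some ray $\mu+\N\alpha$ consists of weights, which forces $\alpha(H)>0$. If $q<0$, then $x^kv=0$ for large $k$. So $V$ is a sum of finite dimensional $\fsl_2$-modules, and $s_\alpha$ permutes the weights. In this case no ray in the direction $\pm\alpha$ consists of weights, since otherwise there would be one in each direction. This gives (ii) and (iii). For (iv), evaluate $h_x\geq0$ along a ray in the direction $\beta$.
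\end{proof}

For a real functional $\mu$ on $\fh_\R$, define a hermitian form on each root space by
\[ B_\mu(x,y):=\mu([x^*,y]). \]
If $\mu,\alpha\in\Sigma$, then $B_\mu$ is positive semidefinite on $\fg_\alpha$ and negative semidefinite on $\fg_{-\alpha}$. In particular, the Heisenberg vectors in $\fg_\alpha$ form, together with $0$, a subspace: the null space of $B_\alpha$. This justifies the following definition.

\begin{Definition}(Radical)
The \emph{radical} $\fr$ of $\fg$ is the largest ideal all of whose root vectors are Heisenberg. It is $*$-invariant.
\end{Definition}

\subsection{Primitive pairs}

\emph{From here to the end of Section~\ref{sec:rad}, we assume that $\fg$ has finite rank and that $H$ is subexponential.} Let $\cC$ be the set of nonnegative linear combinations of $\Sigma$. Its nonzero elements have positive energy.

\begin{Lemma}{\rm (Growth and integrability)}\label{lem:growth}
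\begin{itemize}
\item[\rm(i)] There is an $E_0$ such that no root vector of nonnegative energy vanishes on $V_{\leq E_0}$. Hence $\sum_{|\alpha(H)|\leq E}\dim\fg_\alpha\leq2N(E_0)N(E+E_0)$.
\item[\rm(ii)] For $\gamma\in\Delta_c$, the $\fsl_2$-modules $\bigoplus_{k\in\Z}\fg_{\beta+k\gamma}$ are finite dimensional, and $\dim\fg_\gamma=1$. The reflection $s_\gamma$ preserves $\Delta_c$, $\Sigma$ and the set of noncompact roots.
\item[\rm(iii)] If $\gamma\in\Delta_c$ and $\beta\in\cC$, then the segment $[\beta,s_\gamma\beta]$ lies in $\cC$. We have $\R\gamma\cap\cC=\{0\}$ and $\Delta\cap\cC=\Sigma$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) Choose $E_0$ so that $\fh$ acts faithfully on $V_{\leq E_0}$. If $x$ has nonnegative energy and vanishes there, then so does $h_x$, contrary to Lemma~\ref{lem:pos}(i). Restriction to $V_{\leq E_0}$ is $\fh$-equivariant, so it is injective on the sum of these root spaces.

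(ii) Put $H':=H-\frac12\gamma(H)\gamma^\vee$. Then $\mu(H')=\frac12(\mu(H)+(s_\gamma\mu)(H))$, so $H'$ is again a Hamiltonian. As $\gamma(H')=0$, the argument of (i) for $H'$ gives finite dimensionality. The module $\fh\oplus\bigoplus_{k\neq0}\fg_{k\gamma}$ has only one nontrivial irreducible summand, because $\ad e$ has rank one on $\fh$. So $\dim\fg_\gamma=1$. The $*$-automorphism $\exp(\frac\pi2\ad(e-f))$ induces $s_\gamma$, so $s_\gamma$ preserves $\Delta$ and the types. It preserves $\Sigma$ by Lemma~\ref{lem:pos}(iii).

(iii) The cone $\cC$ is convex and $s_\gamma$-invariant, and contains no line.
\end{proof}

By a \emph{subquotient} of $\fg$ we mean the quotient $\fm$ of a $*$-subalgebra containing $\fh$ by a $*$-ideal. It inherits the root decomposition, and its roots vanish on the part of $\fh$ that is divided out. The next lemma is the only place where subexponential growth is used.

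\begin{Lemma}{\rm (Primitive pairs)}\label{lem:pair}
Let $x\in\fm_\alpha$ and $y\in\fm_\beta$ be root vectors of a subquotient, with $\alpha,\beta\in\Sigma\cup\Delta_c$ and $[x^*,y]=0$. Put
\[ a:=\alpha(h_y),\qquad b:=\beta(h_x),\qquad q:=\alpha(h_x),\qquad y_k:=(\ad x)^ky. \]
\begin{itemize}
\item[\rm(i)] If $a>0$ and $b>0$, then $\alpha$ and $\beta$ are compact and $\alpha(\beta^\vee)\beta(\alpha^\vee)\leq4$.
\item[\rm(ii)] We have $[x^*,y_1]=by$, $[y^*,y_1]=-ax$, and $[y^*,y_k]=0$ for $k\geq2$. For $k\geq1$,
\[ h_{y_k}=c_k\,(b\,h_y+ka\,h_x),\qquad c_k:=\prod_{j=2}^kj\big(b+\tfrac12(j-1)q\big). \]
\item[\rm(iii)] If $\beta\in\Sigma$, $a=0$ and $b>0$, then $\alpha(h_{y_k})=\beta(h_{y_k})=0$ for all $k\geq0$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) Suppose that the conclusion fails. Then $\alpha$ and $\beta$ are linearly independent, or they both lie in $\Sigma$. The elements $e_1:=x$, $e_2:=y$, $f_i:=e_i^*$ and $h_i:=[e_i,f_i]$ satisfy
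\begin{equation}\label{eq:contra}
[h_1,h_2]=0,\quad [e_i,f_j]=\delta_{ij}h_i,\quad[h_i,e_j]=a_{ij}e_j,\quad[h_i,f_j]=-a_{ij}f_j,
\end{equation}
with $a_{12}=-b<0$ and $a_{21}=-a<0$. Either $a_{ii}\leq0$, or $e_i$ is compact, $a_{ii}=2$ and $a_{ij}\in\Z$. So $(a_{ij})$ is the matrix of a symmetrisable generalised Kac--Moody algebra. The positive part $\fn$ of that algebra is the quotient of the free Lie algebra $\tilde\fn$ on $e_1,e_2$ by the ideal $\tau$ generated by the elements $(\ad e_i)^{1-a_{ij}}e_j$ with $a_{ii}=2$ and $j\neq i$ (\cite{Bo88}, \cite[Thms.~9.11, 11.13.1]{Ka90}).

The algebra $\fn$ contains a free Lie algebra on two homogeneous generators. This is clear if there is no relation. If there is one relation, say for $i=1$, take $e_2$ and $[e_1,e_2]$: the algebra $\fn$ maps onto the semidirect product of $\C e_1$ with the free Lie algebra on the $(\ad e_1)^ke_2$, $0\leq k\leq-a_{12}$ (cf.\ \cite{Ju98}). If there are two, then $a_{12}a_{21}>4$, and we have a Kac--Moody algebra of indefinite type. It has a positive root $\theta$ of negative norm, all $n\theta$ with $n\geq1$ are roots, and $\bigoplus_{n\geq1}\fn_{n\theta}$ is free on homogeneous generators (\cite[\S\S5.5, 5.6, 9.12, 11.12]{Ka90}; see also \cite[\S3]{Mq18}).

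Let $K$ be the kernel of $\tilde\fn\to\fm$. We claim that $K\subseteq\tau$. Otherwise, choose an $\fh$-weight vector $u\in K\setminus\tau$ whose longest bracket is as short as possible. Nonzero brackets of length at least two have weight $m\alpha+n\beta$ with $m,n\geq1$, which differs from $\alpha$ and $\beta$. Moreover, $x$ and $y$ are linearly independent, because $[x^*,y]=0\neq h_x$. So all terms of $u$ have length at least two. By \eqref{eq:contra}, the elements $[f_i,u]$ lie in $K$. They are shorter, so they lie in $\tau$. An element of $\fn$ which commutes with both $f_i$ is zero \cite[Lemma~1.5]{Ka90}, so $u\in\tau$. This contradiction proves the claim.

The brackets of length at most $n$ in $x$ and $y$ therefore span a space whose dimension grows exponentially in $n$. Their energies are $O(n)$. By Lemma~\ref{lem:growth}(i), $H$ is not subexponential, a contradiction.

(ii) Write $\partial:=\ad x^*$. Then $\partial y_k=k(b+\frac12(k-1)q)y_{k-1}$. Since $[y^*,x]=0$, we have $[y^*,y_k]=(\ad x)^kh_y$. This gives the first three formulae. From $y_k^*=(-\partial)^ky^*$ and the Leibniz rule,
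\[ h_{y_k}=\sum_{j=0}^k\binom kj(-\partial)^{k-j}[y^*,\partial^jy_k]. \]
Only $j=k$ and $j=k-1$ contribute, and they give $c_kb\,h_y$ and $c_kka\,h_x$.

(iii) By (ii), $y_1\neq0$ and $[y^*,y_1]=0$. The root $\alpha+\beta$ lies in $\Sigma$; for compact $\alpha$, this is because it lies in $[\beta,s_\alpha\beta]$. We have $(\alpha+\beta)(h_y)=\beta(h_y)$ and $\beta(h_{y_1})=b\,\beta(h_y)$. So (i), applied to $(y,y_1)$, gives $\beta(h_y)=0$. Finally, $h_{y_k}\in\R h_y$ by (ii).
\end{proof}

\subsection{Cartan integers}

Suppose that $\gamma,\gamma'\in\Delta_c$ satisfy $\gamma'(\gamma^\vee)=\gamma(\gamma'^\vee)=2$. Put $\beta:=\gamma'-\gamma$, $c:=\gamma'^\vee-\gamma^\vee$ and $T:=s_\gamma s_{\gamma'}$. Then $T\mu=\mu+\mu(c)\gamma-\mu(\gamma'^\vee)\beta$. Hence, for all $k\in\Z$,
\begin{equation}\label{eq:transl}
T^k\mu\in\mu+k\mu(c)\gamma+\R\beta,\qquad\text{and}\qquad
T^k\mu=\mu-k\mu(\gamma^\vee)\beta\ \text{ if }\mu(c)=0.
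\end{equation}

\begin{Lemma}{\rm (Pairs of compact roots)}\label{lem:cpt}
Let $\gamma,\gamma'\in\Delta_c$.
\begin{itemize}
\item[\rm(i)] We have $|\gamma'(\gamma^\vee)|\leq4$ and $0\leq\gamma'(\gamma^\vee)\gamma(\gamma'^\vee)\leq4$.
\item[\rm(ii)] If $\beta:=\gamma'-\gamma\in\cC\setminus\{0\}$, then $\gamma'(\gamma^\vee)=\gamma(\gamma'^\vee)=2$. In this case, $\gamma(h)=0$ for every $h\in\fh_\R$ with $h\geq0$ on $V$ and $\beta(h)=0$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) Let $e\in\fg_\gamma$, and suppose that $\gamma'(\gamma^\vee)\neq0$. The line $\fg_{\gamma'}$ lies in a nontrivial irreducible module for the $\fsl_2$ of $\gamma$. Let $y\in\fg_{\gamma''}$ be its lowest weight vector. Since $\gamma'\in[\gamma'',s_\gamma\gamma'']$, the root $\gamma''$ is not in $\pm\cC$, so it is compact. As $[e^*,y]=0$ and $[e,y]\neq0$, each of $e$ and $y$ is a lowest weight vector of a nontrivial module for the $\fsl_2$ of the other. So $\gamma''(\gamma^\vee)$ and $\gamma(\gamma''^\vee)$ are negative integers, and Lemma~\ref{lem:pair}(i) gives $|\gamma'(\gamma^\vee)|\leq|\gamma''(\gamma^\vee)|\leq4$.

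If $p:=\gamma'(\gamma^\vee)\gamma(\gamma'^\vee)$, then $((s_\gamma s_{\gamma'})^k\gamma)(\gamma^\vee)=\lambda^k+\lambda^{-k}$ with $\lambda+\lambda^{-1}=p-2$. These numbers are bounded, so $0\leq p\leq4$.

(ii) If $\gamma'(\gamma^\vee)\leq1$, then $\beta(\gamma^\vee)\leq-1$, so that $\gamma'\in[\beta,s_\gamma\beta]\subseteq\cC$. This is impossible, so $\gamma'(\gamma^\vee)\geq2$. The pair $(-\gamma',-\gamma)$ gives $\gamma(\gamma'^\vee)\geq2$ in the same way, and by (i) both numbers equal $2$. Now apply \eqref{eq:transl} to the weights of $V$. Their energies are bounded below and $\gamma^\vee\neq0$, so $c\neq0$. For a weight with $\mu(c)\neq0$, we get $\mu(h)+k\mu(c)\gamma(h)\geq0$ for all $k\in\Z$. Hence $\gamma(h)=0$.
\end{proof}

Let $\Theta$ be the span of the noncompact roots, $\Theta^\perp\subseteq\fh$ its annihilator, and
\[ \Delta_0:=\{\gamma\in\Delta_c:\gamma^\vee\in\Theta^\perp\}. \]

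\begin{Lemma}{\rm (Compact and noncompact roots)}\label{lem:mixed}
The set $\Delta_c\setminus\Delta_0$ is finite and contained in $\Theta$.
\end{Lemma}

\begin{proof}
We first show that $|\alpha(\gamma^\vee)|\leq2$ for noncompact $\alpha$ and compact $\gamma$. If not, we may assume that $\alpha\in\Sigma$ and $\alpha(\gamma^\vee)\leq-3$. With $e\in\fg_\gamma$, the space $\fg_\alpha$ is spanned by vectors $y_k=(\ad e)^ky$, where $y\in\fg_\beta$, $\beta=\alpha-k\gamma$ and $[e^*,y]=0$. Here $b:=\beta(h_e)=-\beta(\gamma^\vee)\geq3+2k$. Since $\alpha\in[\beta,s_\gamma\beta]$, we have $\beta\notin-\Sigma$. If $\beta$ were compact, then Lemma~\ref{lem:cpt}(i) would give $k=0$ and $\beta=\alpha$. So $\beta\in\Sigma$.

Put $p:=\beta(h_y)$ and $a:=\gamma(h_y)$. Then $a\leq0$ by Lemma~\ref{lem:pair}(i), and $p+ba=(s_\gamma\beta)(h_y)\geq0$. If $a<0$, then $p+2a>0$. But $y_2$ is a root vector for $\beta+2\gamma\in\Sigma$ with $[y^*,y_2]=0$ and
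\[ (\beta+2\gamma)(h_y)=p+2a,\qquad\beta(h_{y_2})=2(b-1)b\,(p+2a), \]
which contradicts Lemma~\ref{lem:pair}(i). So $a=0$, and $\alpha(h_{y_k})=0$ by Lemma~\ref{lem:pair}(iii). Thus $\fg_\alpha$ is spanned by Heisenberg vectors, which is a contradiction.

It follows that there are only finitely many functionals $\gamma^\vee|_\Theta$. If $\gamma\in\Delta_c\setminus\Delta_0$, choose a noncompact $\alpha\in\Sigma$ with $\alpha(\gamma^\vee)\neq0$. Then $\gamma\in\R(\alpha-s_\gamma\alpha)\subseteq\Theta$. If $\gamma'^\vee|_\Theta=\gamma^\vee|_\Theta$, then also $\gamma'\in\Theta$, so \eqref{eq:transl} applies. It gives $\alpha+k\alpha(\gamma^\vee)(\gamma'-\gamma)\in\Sigma$ for all $k\in\Z$. Only finitely many roots in $\Sigma$ have energy at most $\alpha(H)$, so $\gamma'=\gamma$.
\end{proof}

\subsection{Heisenberg vectors and ideals}

\begin{Lemma}{\rm (Action of Heisenberg vectors)}\label{lem:heis}
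Let $y\in\fg_\beta$, $\beta\in\Sigma$, be Heisenberg, and let $\nu$ be a root with $\nu(h_y)>0$. Then $\nu-k\beta\notin\Delta\cup\{0\}$ for large $k$, and all root vectors in $\fg_\nu$ are Heisenberg. In particular, all compact and all noncompact roots vanish on $h_y$.
\end{Lemma}

\begin{proof}
The functionals in $\nu+\Z\beta$ all take the same positive value on $h_y$. So none of them lies in $-\cC$, and by Lemma~\ref{lem:cpt}(ii) at most one is a compact root. This gives the first assertion. Thus $\ad y^*$ is locally nilpotent on $M:=\bigoplus_k\fg_{\nu+k\beta}$, and $[\ad y^*,\ad y]$ is a nonzero scalar on $M$. Such a module is spanned by the vectors $w_k=(\ad y)^kw$, where $w\in M$ is a root vector with $[y^*,w]=0$ \cite[Lemma~9.13]{Ka90}.

Let $\omega$ be the root of $w$. As $\omega(h_y)>0$, we have $[y,w]\neq0$. If $\omega$ were compact, then $y$ would be a lowest weight vector of a nontrivial module for the $\fsl_2$ of $\omega$. This would give $\beta(h_w)>0$, contrary to Lemma~\ref{lem:pair}(i). So $\omega\in\Sigma$, and $\beta(h_w)=0$ by the same lemma. By Lemma~\ref{lem:pair}(iii), every nonzero $w_k$ is Heisenberg.
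\end{proof}

\begin{Lemma}{\rm (Ideals from stabilisers)}\label{lem:ideal}
For $S\subseteq\Sigma$, let $I(S)$ be the span of $S^\perp\subseteq\fh$ and of all root vectors $u$ with $h_u\in S^\perp$. Suppose that the weights of $\fg/(I(S)+\fh)$ lie in the span of $S$, and that only finitely many of them are compact. Then $I(S)$ is a $*$-ideal.
\end{Lemma}

\begin{proof}
Extend $\mu\in S$ to $\fg$ by zero on the root spaces. Its stabiliser $\fg^\mu:=\{x:\mu([x,\fg])=0\}$ is a $*$-subalgebra which contains $\fh$ and meets each root space in the null space of $B_\mu$. As $B_\mu$ is semidefinite on each root space, $I(S)+\fh=\bigcap_{\mu\in S}\fg^\mu$.

Let $u\in I(S)\cap\fg_\beta$ and $\mu\in S$. We claim that $u$ and $u^*$ act trivially on $M:=\fg/\fg^\mu$. By hypothesis, $h_u$ does. This proves the claim if $u$ is compact, so let $\beta\in\Sigma$. On $M$, the operators $\ad u$ and $\ad u^*$ commute, and they are mutually adjoint for $B_\mu$ because $u^*\in\fg^\mu$. Fix $\alpha$ and put $M_k:=M_{\alpha+k\beta}$. Then
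\[ t:=\tr(\ad u^*\ad u|_{M_k})=\tr(\ad u\ad u^*|_{M_{k+1}})=\tr(\ad u^*\ad u|_{M_{k+1}}) \]
is independent of $k$. The form $B_\mu$ is definite on $M_k$, of sign $\epsilon_k$ say, and
\[ t=\epsilon_k\epsilon_{k+1}\,\|\ad u|_{M_k}\|^2_{\rm HS}. \]
If some $M_k$ is zero, then $t=0$. Otherwise, $\epsilon_k=1$ for $k\gg0$ and $\epsilon_k=-1$ for $k\ll0$. Then $\epsilon_k\epsilon_{k+1}$ takes both signs, and again $t=0$. This proves the claim.

So $[u,\fg]\subseteq I(S)+\fh$, and also $[u,\fg_{-\beta}]\subseteq S^\perp$. Hence $[u,\fg]\subseteq I(S)$. Finally, $[S^\perp,\fg]\subseteq I(S)$ by the hypothesis on the weights.
\end{proof}

\section{Noncompact roots and the Witt algebra}\label{sec:witt}

In this section, we isolate the noncompact root vectors in a quotient of $\fg$, and determine this quotient. Put
\begin{equation}\label{eq:a}
\fa:=\Theta^\perp+\sum_{\gamma\in\Delta_0}\fg_\gamma+\operatorname{span}\{\text{Heisenberg vectors}\}.
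\end{equation}
By Lemma~\ref{lem:heis}, $\fa=I(S)$ for the set $S$ of noncompact roots in $\Sigma$. So $\fa$ is a $*$-ideal, by Lemmas~\ref{lem:mixed} and~\ref{lem:ideal}. The quotient $\fq:=\fg/\fa$ has finitely many compact roots, and its roots separate the points of $\fh/\Theta^\perp$. Let $\Sigma_\fq$ be the set of its roots in $\Sigma$. For $\beta\in\Sigma_\fq$, the form $B_\beta$ is positive definite on $\fq_\beta$.

\begin{Remark}(A criterion for semisimplicity)\label{rem:ss}
Let $\ff$ be a finite dimensional Lie algebra generated by root spaces for $\fh$. Suppose that all its root spaces are one dimensional, with $\alpha([\ff_\alpha,\ff_{-\alpha}])\neq0$. Its solvable radical is $\fh$-stable and contains no root vector, so it is central. As $\ff$ is perfect, it is semisimple, and the $\ff_\alpha$ are its root spaces in the usual sense.
\end{Remark}

\begin{Proposition}{\rm (The noncompact quotient)}\label{prop:q}
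The algebra $[\fq,\fq]$ is a finite direct sum of $*$-ideals, each of which is finite dimensional simple or a Witt algebra. The Witt summands correspond to the lines through $0$ which contain infinitely many roots of $\fq$.
\end{Proposition}

\begin{proof}
\textbf{Step 1: Injectivity.} Let $\mu,\beta\in\Sigma_\fq$, with $B_\mu$ definite on $\fq_\beta$, and let $x\in\fq_\mu$ be a root vector. Then $\ad x^*$ is injective on $\fq_\beta$. Indeed, if $[x^*,y]=0$ with $y\neq0$, then $\mu(h_y)>0$, so $\beta(h_x)=0$ by Lemma~\ref{lem:pair}(i). Then Lemma~\ref{lem:pair}(iii) for the pair $(y,x)$ gives $\mu(h_x)=0$, which is false. The same argument works in subquotients of $\fq$.

\textbf{Step 2: Lines.} Let $\alpha\in\Sigma_\fq$ be the root of least energy on its ray, and let
\[ \fl:=\Big(\fh/\Theta^\perp\oplus\bigoplus_{c\neq0}\fq_{c\alpha}\Big)\Big/\ker\alpha. \]
Fix $x\in\fl_\alpha$ with $\alpha(h_x)=2$. By Step~1, $\ad x^*$ embeds $\fl_{c\alpha}$ in $\fl_{(c-1)\alpha}$ for $c\geq1$. So all roots of $\fl$ lie in $\Z\alpha$, and $\dim\fl_{n\alpha}$ is a nonincreasing function of $n\in\N$, starting at $1$. If $\fl$ is finite dimensional, it is an irreducible $\fsl_2$-module, so $\fl\cong\fsl_2$.

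Otherwise, all $\fl_{n\alpha}$ are one dimensional. Put $d_0:=\frac12h_x$, $d_1:=x$ and $d_{-1}:=x^*$. For $n\geq2$, define $d_n$ by $[d_{-1},d_n]=(n+1)d_{n-1}$, and put $d_{-n}:=d_n^*$. We claim that
\begin{equation}\label{eq:witt}
[d_m,d_n]=(n-m)d_{m+n}\qquad(m,n\in\Z).
\end{equation}
For $m,n\geq-1$, this follows by induction on $m+n$ from the injectivity of $\ad d_{-1}$. Taking adjoints gives it for $m,n\leq1$. For $n\geq2$, write $[d_{-2},d_n]=p_nd_{n-2}$. Applying $\ad d_1$ gives
\[ (n-3)p_n=-3(n+1)+(n-1)p_{n+1}, \]
so $p_3=9-p_2$, $p_4=6$ and $p_5=7$. Applying $\ad d_{-2}$ to $d_5=[d_2,d_3]$ gives $p_5=3p_2-p_3$. Hence $p_2=4$, and $p_n=n+2$ for all $n$. So \eqref{eq:witt} holds for $m=-1,-2$ and all $n$. Since $d_{-1}$ and $d_{-2}$ generate all $d_m$ with $m<0$, the claim follows. In this case we call $\R\alpha$ a \emph{Witt line}.

\textbf{Step 3: Planes.} We show that in every plane $\Pi$ through $0$, all but finitely many roots of $\fq$ lie on two lines through $0$. This is clear if $S:=\Sigma_\fq\cap\Pi$ lies on two rays. So suppose that it does not; we show that $S$ is then finite.

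Some $\mu\in S$ is interior to the cone generated by $S$. For every such $\mu$ and every $\beta\in S$, the cone contains $\mu-\epsilon\beta$ for small $\epsilon>0$, so $B_\mu$ is definite on $\fq_\beta$. By Step~1, $\beta-\mu$ is zero or a root of $\fq$. It lies in $S$ unless it is compact or $\beta(H)\leq\mu(H)$, which happens for only finitely many $\beta$. So $S$ is covered by finitely many sets $\beta_i+\N\mu$ with $\beta_i\in S$.

If there are two non-proportional interior roots, this shows that $S$ is finite. Otherwise, since $\beta_i+k\mu$ is interior for $k\geq1$, only finitely many roots of $\fq$ lie in $\Pi\setminus\R\mu$. Choose $\beta\in S\setminus\R\mu$. Then $\beta-\mu'$ is such a root for every $\mu'\in S\cap\R\mu$, so $S$ is finite in this case too.

\textbf{Step 4: Decomposition.} Let $\R\alpha$ be a Witt line, and let $\fw\subseteq\fq$ be generated by its root spaces. For a root $\beta\notin\R\alpha$, the $\fw$-module $\bigoplus_k\fq_{\beta+k\alpha}$ has finitely many weights, by Step~3. So it is annihilated by $\fq_{n\alpha}$ for large $|n|$, and then by all of $\fw$ because of \eqref{eq:witt}. Thus $\fw$ commutes with all root spaces off its line. In particular, all roots vanish on $\fw\cap\ker\alpha$. So this space is zero, and $\fw$ is a Witt algebra. It also follows that the Witt lines are linearly independent, hence finite in number.

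The remaining root spaces generate a subalgebra $\ff$ which commutes with every $\fw$, and which therefore has no roots on Witt lines. By Steps~2 and~3, its root spaces are one dimensional, and each plane contains finitely many of its roots. By Remark~\ref{rem:ss}, any two of its root spaces lie in a finite dimensional semisimple subalgebra. So the Cartan integers of $\ff$ are bounded by $3$, and a root of $\ff$ is determined by its values on the coroots. As $\dim\fh<\infty$, there are finitely many roots, and $\ff$ is semisimple. Now $[\fq,\fq]$ is the sum of $\ff$ and the algebras $\fw$. These commute and are centreless, so the sum is direct.
\end{proof}

\section{Compact roots and loop algebras}\label{sec:loop}

We now turn to the ideal $\fa$. We determine the subalgebra $\fk$ generated by the $\fg_\gamma$ with $\gamma\in\Delta_0$, and show that its components become ideals modulo the radical.

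Call two compact roots \emph{adjacent} if $\gamma(\gamma'^\vee)\gamma'(\gamma^\vee)\neq0$. By Lemma~\ref{lem:mixed}, $\Delta_0$ is a union of connected components of $\Delta_c$. We denote these components by $\Delta_j$, and the subalgebras generated by their root spaces by $\fk_j$.

\begin{Proposition}{\rm (The compact components)}\label{prop:k}
There are finitely many $\fk_j$, and they commute. Each is a finite dimensional simple Lie algebra or the derived algebra of an affine Kac--Moody algebra. Its set of real roots is $\Delta_j$, and its simple roots are linearly independent on $\fh$.
\end{Proposition}

\begin{proof}
Order the real functionals on $\fh_\R$ lexicographically, with the energy as first coordinate. Only finitely many positive roots lie below a given one. Call a positive $\gamma\in\Delta_0$ \emph{simple} if $\fg_\gamma$ is not in the subalgebra generated by the $\fg_{\pm\gamma'}$ with $\gamma'\in\Delta_0$ and $0<\gamma'<\gamma$. The vectors $e_i\in\fg_{\gamma_i}$ and $f_i=e_i^*$ of the simple roots $\gamma_i$ generate $\fk$.

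We claim that $[f_i,e_j]=0$ for $\gamma_i<\gamma_j$. Suppose not. The vector $e_j$ lies in an irreducible module for the $\fsl_2$ of $\gamma_i$. This module lies in $\fa$ and is generated by any of its weight vectors. Since $\gamma_j$ is simple, the module has no compact weight strictly between $-\gamma_j$ and $\gamma_j$. Its weight $\gamma_j-\gamma_i$ therefore lies in $\Sigma$. But then $s_{\gamma_i}\gamma_j=\gamma_j-2\gamma_i$ by Lemma~\ref{lem:cpt}(ii), and this is a compact weight of the excluded kind.

By $\fsl_2$-theory, $A:=(\gamma_j(\gamma_i^\vee))$ is a generalised Cartan matrix, possibly of infinite size, and the Serre relations hold. Suppose that a finite connected subdiagram is of indefinite type. Then some linear combination $\theta$ of its roots is negative on all its simple coroots, and it has positive real coroots of unbounded height \cite[Thm.~4.3, Prop.~4.9]{Ka90}. Their images in $\fh$ are coroots of compact roots on which $\theta$ is unbounded, contrary to Lemma~\ref{lem:cpt}(i). So all finite connected subdiagrams are of finite or affine type. A subdiagram of finite type, connected or not, has a nonsingular matrix and hence at most $\dim\fh$ vertices. It follows that $A$ is finite, with components $A_j$ of finite or affine type.

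The simple roots of $A_j$ are linearly independent on $\fh$. Indeed, a relation would be a null vector of $A_j$, so its coefficients would have a common sign, whereas all $\gamma_i$ are positive. By the Serre presentation \cite[Thm.~9.11]{Ka90}, the derived Kac--Moody algebra of $A_j$ maps to $\fk$. The kernel is a proper graded ideal, hence central \cite[Prop.~1.7]{Ka90}. In the affine case, the centre is spanned by $[x^*,x]$ for any imaginary root vector $x$, so the kernel is zero by Lemma~\ref{lem:pos}(i). The images commute and span $\fk$. Their real root vectors are compact and their imaginary root vectors are Heisenberg. So their systems of real roots are the components of $\Delta_0$.
\end{proof}

For affine $\fk_j$, write $\fz(\fk_j)=\C c_j$, and let $\delta_j$ be the minimal positive imaginary root. Then $\cL_j:=\fk_j/\C c_j$ is a twisted or untwisted loop algebra \cite[Thms.~7.4, 8.3]{Ka90}. We use the following known fact \cite{BM86,Az07,Pi10}. The centroid of $\cL_j$ is $\C[t,t^{-1}]$, where $t$ shifts weights by a positive multiple of $\delta_j$, and the kernel of the action $\Der(\cL_j)\to\Der\C[t,t^{-1}]$ on the centroid consists of the inner derivations.

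\begin{Proposition}{\rm (Compact components modulo the radical)}\label{prop:levi}
We have $\fr\subseteq\fa$ and $\fk_j\cap\fr=\fz(\fk_j)$, and $\fk_j+\fr$ is an ideal of $\fg$.
\end{Proposition}

\begin{proof}
Put $\fb:=\fa+\fh$. Let $\fr_j$ be the largest $(\fk_j+\fh)$-submodule of $\fb$ with no weight in $\Delta_j$.

\textbf{Step 1: $\fb=\fk_j+\fh+\fr_j$.} If $\fk_j$ is finite dimensional, then $\fb$ is an integrable, hence semisimple, $(\fk_j+\fh)$-module. Any complement of $\fk_j$ lies in $\fr_j$.

Let $\fk_j$ be affine. The eigenspaces of $\ad c_j$ in $\fb$ for nonzero eigenvalues lie in $\fr_j$, so consider the centraliser $\fb^0$ of $c_j$. A root $\beta\notin\Delta_j$ of $\fb^0$ vanishes on $\gamma^\vee$ for all $\gamma\in\Delta_j$. This is clear if $\beta$ is compact. If $\beta\in\pm\Sigma$, it follows from \eqref{eq:transl} with $\gamma'=\gamma+6\delta_j$, because the energies of the roots $T^k\beta$ have a constant sign. So $\fk_j$ acts trivially on $\fb^0/\fk_j$, and $\fb^0$ acts on $\cL_j$ by derivations.

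The compact root vectors of $\fb^0$ outside $\fk_j$ commute with $\fk_j$, so they lie in $\fr_j$. Let $y\in\fb^0$ be Heisenberg. If its derivation were outer, then so would be that of $y^*$. They would act on the centroid as nonzero multiples of $t^{1+n}\partial_t$ and $t^{1-n}\partial_t$ with $n\neq0$, and $h_y$ would act nontrivially. But $h_y$ commutes with $\fk_j$, by Lemma~\ref{lem:heis}. So there is a $u\in\fk_j$ of the same weight as $y$ with $[y-u,\fk_j]\subseteq\C c_j$. Since $\fk_j$ is perfect, $y-u$ commutes with it, and $y-u\in\fr_j$.

\textbf{Step 2: The radical of $\fb$.} Let $\gamma\in\Delta_j$. By Lemma~\ref{lem:heis} and Proposition~\ref{prop:k}, $B_\gamma$ vanishes on $\fb_\beta$ for $\beta\notin\Delta_j$. So $\gamma$ vanishes on $[\fr_j,\fr_j]\cap\fh$. The $(\fk_j+\fh)$-module $[\fr_j,\fr_j]$ therefore does not contain $\gamma^\vee$, and so it does not contain $\fg_\gamma$. Thus $[\fr_j,\fr_j]\subseteq\fr_j$, and $\fr_j$ is an ideal of $\fb$ by Step~1.

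It follows that $\fr':=\fb\cap\bigcap_j\fr_j$ is the largest ideal of $\fb$ without compact root vectors. Given a root vector $y\in\fb$, choose $u_j\in\fk_j$ with $y-u_j\in\fr_j$. As $\fk_i\subseteq\fr_j$ for $i\neq j$, we get $y-\sum_ju_j\in\fr'$. So $\fb=\fk+\fh+\fr'$.

\textbf{Step 3: $\fr=\fr'\cap\fa$.} Write $I:=\fr'\cap\fa$. Since $\fr$ has no noncompact vectors, $\fr\cap\fh\subseteq\Theta^\perp$. So $\fr\subseteq\fa$, and $\fr\subseteq I$. It remains to show that $[x,I]\subseteq I$ for $x\in\fg_\alpha$ with $\alpha\in\Theta$. The space $I+[x,I]\subseteq\fa$ is an ideal of $\fb$, so it suffices to show that it has no compact root vector.

Suppose that $e=[x,u]\in\fg_\gamma$ is one, with $\gamma\in\Delta_0$ and $u\in I$ of weight $\beta=\gamma-\alpha$. Then $\beta(\gamma^\vee)=2$, so $\beta\neq0$ and $\beta\in\pm\Sigma$. Put $u':=[e^*,u]\in I\cap\fg_{-\alpha}$. We have $[[e^*,x],u]\in I\cap\fh\subseteq\ker\gamma$, and therefore
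\[ \gamma([x,u'])=\gamma([e^*,e])=-2. \]
So $u'$ is a Heisenberg vector, and $\alpha\in\pm\Sigma$. The forms $B_\alpha$ and $B_\beta$ are semidefinite on $\fg_{-\alpha}$. Both vanish on $(u',u')$, since $\alpha(h_{u'})=0=\gamma(h_{u'})$. Hence $u'$ is in the null space of $B_\alpha+B_\beta=B_\gamma$, a contradiction.

\textbf{Step 4.} By Steps~2 and~3, $[\fa,\fk_j]\subseteq\fk_j+\fr$. Since $\fk_j$ is perfect, $[\fg,\fk_j]\subseteq[[\fg,\fk_j],\fk_j]\subseteq[\fa,\fk_j]$. So $\fk_j+\fr$ is an ideal. The proper graded ideal $\fk_j\cap\fr$ of $\fk_j$ is central. Conversely, $\fz(\fk_j)\subseteq\fa\cap\fh$ commutes with $\fk$, so it lies in $\fr'\cap\fa=\fr$.
\end{proof}

\section{The radical}\label{sec:rad}

In this section, we show that the radical is solvable. The key is the following lemma. It is an infinite dimensional analogue of the fact that nilpotent K\"ahler Lie algebras are abelian (cf.\ \cite{Ha57}).

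\begin{Lemma}{\rm (Flatness)}\label{lem:flat}
Let $\fm=\bigoplus_{s\in\R}\fm_s$ be a graded Lie algebra with an antilinear anti-involution such that $\fm_s^*=\fm_{-s}$. Suppose that $\fm_0$ is central and that $\bigoplus_{0<s\leq E}\fm_s$ is finite dimensional for every $E$. Suppose also that for some functional $\lambda$ on $\fm_0$, the form $B(x,y):=\lambda([x^*,y])$ is positive definite on every $\fm_s$ with $s>0$. Then $[\fm,\fm]\subseteq\fm_0$.
\end{Lemma}

\begin{proof}
We compute in $\fm/\fm_0$. For $s,t>0$, let $a,b,c$ run through orthonormal bases of $\fm_s$, $\fm_t$ and $\fm_{s+t}$, and put $A_{ab}^c:=B(b,[a^*,c])$. The Jacobi identity gives
\begin{equation}\label{eq:torsion}
B([a,b],c)=A_{ab}^c-A_{ba}^c.
\end{equation}
So it suffices to show that all $A_{ab}^c$ vanish. For $s>0$ and $t\in\R$, define
\[ \tau(s,t):=\sum_a\tr\big(\ad a^*\ad a\,\big|\,(\fm/\fm_0)_t\big). \]
Since $\ad a$ and $\ad a^*$ commute, $\tau(s,t+s)=\tau(s,t)$. Also $\tau(s,0)=0$. For $s,t>0$, \eqref{eq:torsion} gives $\tau(s,t)=\sum\overline{(A_{ab}^c-A_{ba}^c)}A_{ab}^c$, and so
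\begin{equation}\label{eq:tau1}
\tau(s,t)+\tau(t,s)=\sum_{a,b,c}|A_{ab}^c-A_{ba}^c|^2.
\end{equation}
From $[c,a^*]=-\sum_bA_{ab}^cb$ and $[c^*,b]=\sum_a\overline{A_{ba}^c}\,a^*$, we obtain
\begin{equation}\label{eq:tau2}
\tau(s+t,t)=\tau(s+t,-s)=-\sum_{a,b,c}A_{ab}^c\overline{A_{ba}^c}.
\end{equation}

Suppose that some $A_{ab}^c\neq0$, and choose $s,t$ with this property such that $r:=s+t$ is minimal. By \eqref{eq:tau2} and periodicity, $\tau(r',\,\cdot\,)=0$ for $0<r'<r$. So \eqref{eq:tau1} gives $A_{ab}^c=A_{ba}^c$ for this $s$ and $t$, and then $\tau(r,t)<0$ by \eqref{eq:tau2}. On the other hand, $\tau(r,t)=\tau(r,t)+\tau(t,r)\geq0$ by \eqref{eq:tau1}. This is a contradiction.
\end{proof}

\begin{Proposition}{\rm (Solvability)}\label{prop:solv}
Suppose that all root vectors of $\fg$ are Heisenberg, and that the roots span a space of dimension $d$. Then there are $*$-ideals $\{0\}=I_0\subseteq I_1\subseteq\dots\subseteq I_{d+1}=\fg$ such that the commutator algebra of each $I_{i+1}/I_i$ is central in $\fg/I_i$. In particular, $\fg$ is solvable of derived length at most $2d+2$.
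\end{Proposition}

\begin{proof}
Given $I_i$, let $S_i\subseteq\Sigma$ be the set of roots of $\fg/I_i$ of positive energy, and put $I_{i+1}:=I(S_i)$. It contains $I_i$, because $S_i$ vanishes on $I_i\cap\fh$. So it is a $*$-ideal, by Lemma~\ref{lem:ideal}.

Suppose that $S_i\neq\emptyset$. Let $K$ be the cone generated by the $h_x$, for root vectors $x$ of positive energy. Choose $\beta\in S_i$ such that $K\cap\ker\beta$ spans a space of least dimension, and take $y\in\fg_\beta\setminus I_i$. Then $h_y\in K\cap\ker\beta$. We claim that $h_y\in S_i^\perp$.

If not, then $\nu(h_y)>0$ for some $\nu\in S_i$. Let $w\in(\fg/I_i)_\nu$ be nonzero. If $[y,w]$ were zero, the Heisenberg relations would give $(\ad y^*)^kw\neq0$ for all $k$, contrary to Lemma~\ref{lem:heis}. So $\nu+\beta\in S_i$. But $K\cap\ker(\nu+\beta)=K\cap\ker\beta\cap\ker\nu$ spans a smaller space than $K\cap\ker\beta$. This proves the claim.

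For $i\geq1$, we have $h_y\notin S_{i-1}^\perp$ because $y\notin I_i$. So the span of $S_i$ is strictly smaller than that of $S_{i-1}$. It follows that $S_d=\emptyset$ and $I_{d+1}=\fg$.

We now apply Lemma~\ref{lem:flat} to $I_{i+1}/I_i$, graded by energy. Its part of degree zero is the image of $S_i^\perp$, which is central in $\fg/I_i$. For $i\geq1$, let $\lambda$ be the sum of finitely many elements of $S_{i-1}$ with the same span as $S_{i-1}$. For $i=0$, let $\lambda(h)$ be the sum of the traces of $h$ on $V_{\leq E}$, over the eigenvalues $E\leq E_0$. If $x$ has energy $\varepsilon>0$, then
\[ \tr(h_x|_{V_{\leq E}})=\|x|_{V_{\leq E}}\|_{\rm HS}^2-\|x|_{V_{\leq E-\varepsilon}}\|_{\rm HS}^2\geq\|x|_{V_E}\|_{\rm HS}^2, \]
so $\lambda(h_x)>0$ by Lemma~\ref{lem:growth}(i). In both cases $B_\lambda$ is positive definite, as required.
\end{proof}

\section{The main theorem}\label{sec:main}

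We now drop the assumption of finite rank. The radical $\fr$, the space $\Theta$, the set $\Delta_0$ and the subspace $\fa$ of \eqref{eq:a} are defined for every split dynamical algebra.

\begin{Theorem}{\rm (Structure of split dynamical algebras)}\label{thm:structure}
Let $\fg$ be a split dynamical algebra with subexponential Hamiltonian.
\begin{itemize}
\item[\rm A)] The radical $\fr$ is the largest locally solvable ideal of $\fg$.
\item[\rm B)] The algebra $\fg/\fr$ contains a direct sum $\fs$ of $*$-invariant minimal ideals, each of them standard, whose centraliser is zero. Thus $\fs\subseteq\fg/\fr\subseteq\Der(\fs)$.
\item[\rm C)] If $\fg$ has finite rank, then $\fr$ is solvable, and $\fs$ has finitely many summands, none of type {\rm(S2)}.
\end{itemize}
\end{Theorem}

\begin{proof}
\textbf{Step 1: Localisation.} Let $\Gamma$ run through the directed set of spaces spanned by finitely many roots, and put $\fg_\Gamma:=\fh\oplus\bigoplus_{\alpha\in\Delta\cap\Gamma}\fg_\alpha$. If $F$ is a finite union of cosets of $\Gamma$, then $\fg_\Gamma$ acts on $\bigoplus_{\mu\in F}V^\mu$ by a representation $\pi_F$. We only use sets $F$ which contain a weight, and which are so large that $\Gamma$ is spanned by differences of weights in $F$. Then $\pi_F(\fg_\Gamma)$ is a split dynamical algebra of finite rank with subexponential Hamiltonian, and $\Gamma$ vanishes on $\fh\cap\ker\pi_F$. So $\pi_F$ respects roots and types, and all root vectors in its kernel are Heisenberg. The kernels of the $\pi_F$ intersect in $\{0\}$.

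The subspaces $\fr_\Gamma$ and $\fa_\Gamma$ attached to $\fg_\Gamma$ contain $\ker\pi_F$, and they are the preimages of the corresponding ideals of $\pi_F(\fg_\Gamma)$. For $\Gamma\subseteq\Gamma'$, we have $\fr_{\Gamma'}\cap\fg_\Gamma\subseteq\fr_\Gamma$ and $\fa_{\Gamma'}\cap\fg_\Gamma\subseteq\fa_\Gamma$. From the definitions,
\begin{equation}\label{eq:limit}
\fr=\{x: x\in\fr_\Gamma\text{ for all large }\Gamma\},\qquad
\fa=\{x: x\in\fa_\Gamma\text{ for all large }\Gamma\}.
\end{equation}
In particular, $\fa$ is an ideal containing $\fr$.

By Proposition~\ref{prop:solv}, every $\pi_F(\fr_\Gamma+\fh)$ has derived length at most $2\dim\Gamma+2$. So $\fr_\Gamma$ is solvable, and $\fr$ is locally solvable. An ideal which contains a compact or noncompact root vector contains a copy of $\fsl_2$. This proves A).

\textbf{Step 2: The quotient $\fq:=\fg/\fa$.} By \eqref{eq:limit}, an element of $\fg$ is zero, or nonzero, in $\fq$ if and only if it is so in $\fg_\Gamma/\fa_\Gamma$ for all large $\Gamma$. We apply Proposition~\ref{prop:q} to these quotients. It shows that the root spaces of $\fq$ are one dimensional, and that those on a Witt line commute with all root spaces off that line. As in Step~4 of its proof, each Witt line therefore gives an ideal of $\fq$ isomorphic to the Witt algebra.

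Let $\ff$ be generated by the other root spaces. For large $\Gamma$, any $n$ pairs $\ff_{\pm\alpha}$ generate in $\fg_\Gamma/\fa_\Gamma$ a semisimple algebra of rank at most $n$. Its number of roots is bounded in terms of $n$. So they generate a finite dimensional subalgebra of $\fq$, which is semisimple by Remark~\ref{rem:ss}. Grouping the roots into connected components, we see that $\ff$ is a direct sum of directed unions of finite dimensional simple algebras. These summands are simple, locally finite and of countable dimension, and they have a splitting Cartan subalgebra. By the classification of Neeb and Stumme \cite{NS01}, every such algebra is of type (S1) or (S2). So $[\fq,\fq]$ is a direct sum of standard simple $*$-ideals.

\textbf{Step 3: The compact components.} Fix $\gamma\in\Delta_0$. For $\Gamma\ni\gamma$, let $\fk_\Gamma\subseteq\fg$ be generated by the root spaces of the component of $\gamma$ in $\Delta_c\cap\Gamma$. Each $\pi_F(\fk_\Gamma)$ is described by Proposition~\ref{prop:k}. For $F\subseteq F'$, the kernel of $\pi_{F'}(\fk_\Gamma)\to\pi_F(\fk_\Gamma)$ is a proper graded ideal, hence central. It is zero, because the two algebras have centres of the same dimension. So $\fk_\Gamma$ is itself finite dimensional simple or derived affine. These algebras increase with $\Gamma$; let $\fk(\gamma)$ be their union. If they are all finite dimensional, then $\fk(\gamma)$ is of type (S1) or (S2), again by \cite{NS01}.

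Otherwise, we claim that they stabilise. Let $x\in\fg_\delta$, $\delta\in\Sigma$, be an imaginary root vector of some $\fk_{\Gamma_0}$, and choose $v\in V^\mu$ with $h_xv\neq0$. Let $\Gamma\supseteq\Gamma_0$, and let $\fk_\Gamma$ have $\ell+1$ simple roots. Then $6\delta$ is a root of $\fk_\Gamma$ of multiplicity $\ell$ \cite[Cors.~7.4, 8.3]{Ka90}. For each of its root vectors $y$, both $h_y$ and $h_x$ span the centre of $\fk_\Gamma$. Hence $\|yv\|^2\geq\la v,h_yv\ra>0$, and so
\[ \ell\leq\dim V^{\mu+6\delta}<\infty. \]
Once $\ell$ has reached its maximum, the span of the roots of $\fk_\Gamma$ no longer changes, and neither does $\fk_\Gamma$. This proves the claim.

Next, let $z=[x,e]$, where $x\in\fg$ is a weight vector and $e\in\fk(\gamma)$ is a compact root vector. If $z$ has weight zero, then $x\in\C e^*$ and $z\in\fk(\gamma)$. Suppose that it has weight $\beta\neq0$. The space $\fk(\gamma)_\beta$ is finite dimensional, so it lies in $\fk_\Gamma$ for large $\Gamma$. By Proposition~\ref{prop:levi}, there is then a unique $u_\Gamma\in\fk(\gamma)_\beta$ with $z-u_\Gamma\in\fr_\Gamma$. By uniqueness, $u_\Gamma$ is independent of $\Gamma$, so $z\in\fk(\gamma)+\fr$ by \eqref{eq:limit}. Thus $\fk(\gamma)+\fr$ is an ideal. Similarly, $\fk(\gamma)\cap\fr=\fz(\fk(\gamma))$. So the image of $\fk(\gamma)$ in $\fg/\fr$ is a standard $*$-ideal. It is minimal, since it has no nonzero proper graded ideal.

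\textbf{Step 4: Conclusion.} Let $\fs'$ be the direct sum of the distinct minimal ideals found in Step~3, and let $\fc$ be its centraliser in $\fg/\fr$. The preimage in $\fg$ of $\fc\cap(\fa/\fr)$ is an ideal with only Heisenberg root vectors, so $\fc\cap(\fa/\fr)=\{0\}$. We may therefore identify $\fc$ with an ideal of $\fq$. By Step~2, $\fs'':=\fc\cap[\fq,\fq]$ is a direct sum of standard minimal $*$-ideals. Put $\fs:=\fs'\oplus\fs''$.

The centraliser of $\fs$ lies in $\fc$. As an ideal of $\fq$, it meets $[\fq,\fq]$ trivially. So it lies in $\fh/\Theta^\perp$ and is annihilated by all roots of $\fq$, which means that it is zero. This proves B). Part C) follows from Propositions~\ref{prop:q}, \ref{prop:k} and~\ref{prop:solv}.
\end{proof}

\begin{Theorem}{\rm (Main theorem)}\label{thm:main}
Let $G$ be a locally convex Lie group with a smooth projective unitary representation of discrete positive energy. Then at least one of the following holds.
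\begin{itemize}
\item[\rm A)] There is a $\kappa>0$ such that $N(E)\geq e^{\kappa E}$ for all large $E$.
\item[\rm B)] The algebra $\dd\rho(\Lie(G^\sharp)_\C)$ has the same weak closure as a split dynamical algebra $\fg$ with locally solvable radical $\fr$ and $\fs\subseteq\fg/\fr\subseteq\Der(\fs)$, where $\fs$ is a direct sum of standard Lie algebras.
\end{itemize}
In particular, {\rm B)} holds if $\tr e^{-\beta H}<\infty$ for all $\beta>0$.
\end{Theorem}

\begin{proof}
If A) fails, then $H$ is subexponential. Combine Proposition~\ref{prop:split} with Theorem~\ref{thm:structure}.
\end{proof}

\begin{Remark}(Real forms)
The proof also determines the involution on the summands of types (S3) and (S4). It is given by $e_i^*=f_i$ and by $d_n^*=d_{-n}$, respectively. So the corresponding real Lie algebras are the polynomial twisted loop algebras of \emph{compact} simple Lie algebras, and the trigonometric polynomial vector fields on the circle. Their smooth versions are the Lie algebras considered in \cite[\S\S10.2, 10.3]{JN15}.
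\end{Remark}

\section{Applications}\label{sec:appl}

We first describe a situation in which no closure is needed. We then show that no part of the main theorem can be omitted.

\subsection{Finitely many conserved charges}

\begin{Corollary}{\rm (Periodic time evolution)}\label{cor:periodic}
Let $G$ be a locally convex Lie group with complete Lie algebra, and let $\T\to G$ be a smooth homomorphism whose fixed point algebra in $\Lie(G)$ is finite dimensional. Suppose that $G$ has a smooth projective unitary representation, with $\dd\rho$ injective on $\Lie(G^\sharp)$, in which the Hamiltonian of $\T$ satisfies $\tr e^{-\beta H}<\infty$ for all $\beta>0$.

Then the $\T$-finite elements form a dense subalgebra $\fg$ of $\Lie(G^\sharp)_\C$. It has a solvable ideal $\fr$ with $\fs\subseteq\fg/\fr\subseteq\Der(\fs)$, where $\fs$ is a finite direct sum of finite dimensional simple algebras, twisted or untwisted loop algebras, and Witt algebras.
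\end{Corollary}

\begin{proof}
By completeness, the Fourier components for the adjoint action of $\T$ exist, and $\fg=\bigoplus_{n\in\Z}\fg_n$ is dense by Fej\'er's theorem. By Lemma~\ref{lem:torus}, $V\subseteq\cH^\infty$. Since $V$ is dense in $\cH$, we may identify $\fg$ with a dynamical algebra on $V$.

The algebra $\fg_0$ is finite dimensional, so it acts faithfully on some $V_{\leq E_0}$. Let $x\in\fg_n$ raise the energy and vanish on $V_{\leq E_0}$. Then $[x^*,x]=0$, so $\|xv\|=\|x^*v\|$ for all $v$. If $v$ were an eigenvector of least energy with $xv\neq0$, then $x^*v$ would be one of smaller energy. So $x=0$.

Let $\fh$ be the span of a maximal commuting set of hermitian elements of $\fg_0$. By the above, restriction to $V_{\leq E_0}$ embeds each $\fg_n$ of nonnegative energy in a finite dimensional space on which $\fh$ acts diagonalisably. So $\fg$ is split of finite rank, and Theorem~\ref{thm:structure} applies.
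\end{proof}

\subsection{Algebras without a group}

Proposition~\ref{prop:split} holds for all dynamical algebras, and hence so does the dichotomy of Theorem~\ref{thm:main}. For example, take a unitary module of a vertex operator algebra whose character $\tr q^{L_0}$ converges for $0<q<1$. Then every $*$-invariant Lie algebra of modes which contains $L_0$ has, up to weak closure, the structure of Theorem~\ref{thm:structure}. Fields of higher spin thus contribute no new simple constituents.

\subsection{Sharpness}

\begin{Example}(All standard algebras occur)
Type (S1) occurs in finite dimensional representations of compact groups. Let $W$ have an orthonormal basis with energies $1,2,3,\dots$. Then $\fsl_\infty$ acts on $W$, and $\mathfrak{so}_\infty$ and $\mathfrak{sp}_\infty$ act by quadratic operators on the fermionic and bosonic Fock spaces of $W$. Types (S3) and (S4) occur in the unitary highest weight modules of affine algebras and of the Virasoro algebra. In all these cases $\log N(E)=O(\sqrt E)$.
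\end{Example}

\begin{Example}(Large radicals)
Let $\fg$ be a split dynamical algebra on $V$, with $H>0$ and with finite partition function for all $\beta>0$. On the symmetric algebra $S(V)$, the action of $\fg$, the creation and annihilation operators and the identity span a new split dynamical algebra. Its partition function $\prod_E(1-e^{-\beta E})^{-\dim V_E}$ is again finite, and the creation and annihilation operators lie in its radical. Iterating this gives radicals which are not nilpotent. Starting from a Virasoro module, one obtains algebras of finite rank whose growth is faster than any polynomial.
\end{Example}

\begin{Example}(The growth condition)
Let $\fg$ be a Kac--Moody algebra of rank two and of indefinite type. Let $V$ be a nontrivial irreducible integrable highest weight module, which is unitary \cite[Thm.~11.7]{Ka90}, and let $H$ define the principal gradation. Then $N(E)=O(2^E)$, so $\tr e^{-\beta H}$ is finite for $\beta>\log2$. The algebra $\fg$ is simple and split of finite rank, but it is not standard. So in Theorem~\ref{thm:structure}, it is not enough that the partition function be finite at low temperatures.
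\end{Example}

\end{document}
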